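# ANDERSON'S TOWER OF STATES FOR THE VILLAIN MODEL. RIGID ROTATION AT A FIXED LOW TEMPERATURE

Claude

*Autonomous unpublished manuscript*

We study the transfer operator $e^{-H}$ of Villain rotators on a periodic cube of side $L$ in $\mathbb Z^d$, $d\ge2$. The temperature is low but does not depend on $L$. The spectrum of $H$ is determined, as $L\to\infty$, up to excitation energies of order $1/L$. It is that of one rigid rotor, with levels $n^2/(2\chi L^d)$, together with free spin waves, and there are no other states. The constant $\chi$ is the helicity modulus. As a consequence, the direction of the magnetization performs a Brownian motion on the circle on the time scale $L^d$.

**1. Introduction.** Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, $d\ge2$, and $V=L^d$. A configuration of rotators is a point $\theta=(\theta_x)_{x\in\Lambda}$ of $(\mathbb R/2\pi\mathbb Z)^\Lambda$, which carries its normalized Haar measure. The Villain weight at inverse temperature $\beta$ is $v(\alpha)=\sum_{l\in\mathbb Z}e^{-l^2/2\beta}e^{il\alpha}$. The transfer operator has the kernel

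$$(1.1)\qquad U(\theta)^{1/2}\prod_{x\in\Lambda}v(\theta_x-\theta'_x)\,U(\theta')^{1/2},\qquad U(\theta)=\prod_{\langle x,y\rangle}v(\theta_x-\theta_y).$$

It is positive, injective and of trace class, and we write it as $e^{-H}$. It commutes with the charge $Q=-i\sum_x\partial/\partial\theta_x$. Let $E_n=E_{n,0}\le E_{n,1}\le\cdots$ be the eigenvalues of $H$ on $\mathcal H_n=\{Q=n\}$, and let $\psi_n\in\mathcal H_n$ be a normalized eigenfunction for $E_n$. By the Perron–Frobenius theorem, $E_0$ is the bottom of the whole spectrum and we may take $\psi_0>0$. The ground state transform of (1.1) defines a reversible Markov chain $(\theta(t))_{t\in\mathbb Z}$ with stationary density $\psi_0^2$. Its law is the Gibbs measure on the cylinder $\mathbb Z\times\Lambda$.

Anderson [1] argued that a finite system with a broken continuous symmetry behaves at its lowest energies like a rigid rotor. In the present setting the prediction, developed in [9, 14, 18], reads

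$$(1.2)\qquad H-E_0\approx\frac{Q^2}{2\chi V}+\frac{2\pi}{L}\sum_{p\in\mathbb Z^d\setminus\{0\}}|p|\,N_p,\qquad N_p=0,1,2,\dots.$$

The first term is the *tower of states*, and $\chi V$ is its moment of inertia. The second describes spin waves.

We prove (1.2) for every sufficiently large fixed $\beta$. There is a microscopic and a macroscopic statement. Microscopically, $V(E_n-E_0)\to n^2/2\chi$ for each $n$, every other state of charge $n$ lies at least $c/L$ above $E_n$, and (1.2) gives all eigenvalues of order $1/L$, with their multiplicities, up to $o(1/L)$; see Theorem 3.1. The Fisher–Privman formula for the correlation length of the cylinder follows; see Corollary 3.2. Macroscopically, the length of the magnetization does not fluctuate, and its direction at time $tV$ converges to

$$(\text{Brownian motion on the circle})/\sqrt{\chi};$$

see Theorem 4.1.

Section 2 separates the rigid rotation from the deformations and bounds the Hessian for the latter. The two theorems are stated and proved in Sections 3 and 4. They rest on a finite-size estimate whose proof occupies Section 5. Some remarks are collected in Section 6.

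The statement of Theorem 4.1 is modeled on a result of Funaki [12]. He split the configuration of a crystal orthogonally into a least-squares rigid motion and a deformation, controlled the deformation by the positivity of the Hessian, and obtained a Brownian motion on the symmetry group governed by the moments of inertia. There the temperature tends to zero with the size of the system. At a fixed temperature vortices have positive density, and the Hessian in the angles is not positive. We make a similar splitting in the conjugate variables, the currents, where positivity holds everywhere once the vortices have been summed.

The closest rigorous results on the tower are due to Horsch and von der Linden [15], Koma and Tasaki [16] and Tasaki [21]. For general quantum lattice systems with long-range order, they construct trial states and obtain upper bounds of order $n^2/V$. These bounds do not determine the levels or exclude other low states. Excitation spectra have been determined for Bose gases in the mean-field and Gross–Pitaevskii limits [20, 3], where the interaction is scaled with the size. As far as we know, (1.2) has not been proved for a non-solvable short-range model at fixed coupling in $d\ge2$.

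Several tools are borrowed. The summation of vortices is due to Fröhlich and Spencer [11]. We use it in the convex form of Bauerschmidt [2] and of Dario and Wu [5, 6], who obtained asymptotics of correlations of the Villain model in infinite volume. The study of convex fields through a linearized equation and through coupled Langevin dynamics goes back to [19] and [13].

Only the Villain interaction at large $\beta$ is treated here. We do not prove the corresponding statements for the cosine interaction or for the Heisenberg antiferromagnet.

**2. Rigidity in the current representation.** Set

$$D=d+1,\qquad\sigma=\beta/8D,\qquad\delta=e^{-\sigma}.$$

Positive constants $C,c$ depend only on $d$, while those in $O(\cdot)$ may also depend on $\beta$. We take $\beta\ge\beta_0(d)$, so that $\beta\delta$ is as small as needed, and then $L$ large. A quantity is *negligible* if it is $O(\exp(-cL^{1/4}))$, uniformly in the other parameters.

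2.1. *Currents.* Let $L\le T\le L^2$ and $\mathbb T=(\mathbb Z/T\mathbb Z)\times\Lambda$. Discrete forms on $\mathbb T$ are identified with periodic forms on $\mathbb Z^D$. We write $\mathsf d$ for the exterior derivative, $\mathsf d^*$ for its adjoint, $\Delta\le0$ for the Laplacian, and $|\cdot|=\|\cdot\|_2$. The 1-form $e_\mu$, $0\le\mu\le d$, equals one on the edges of direction $\mu$ and zero on the others; $\mu=0$ is time. Let

$$\mathcal J=\{j;\ \mathsf d^*j=0,\ (j,e_0)=0\}$$

be the space of real divergence-free 1-forms with no flux through the time slices, and let $\mathcal K$ be the lattice of its integer elements. For an integer 1-form $I$ put

$$Z(I)=\sum_{K\in\mathcal K}e^{-|I+K|^2/2\beta}.$$

Inserting the Fourier series of $v$ and integrating out the angles, we get

$$(2.1)\qquad Z_n(T):=\operatorname{Tr}_{\mathcal H_n}e^{-TH}=Z(I)$$

for any divergence-free $I$ with flux $n$ through the time slices.

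2.2. *Orthogonal decomposition.* Let $P$ be the orthogonal projection onto $\mathcal J$, and write

$$I=a+PI,\qquad a=(1-P)I.$$

In (2.1) we have $a=(n/V)e_0$. This is the current of a rigid rotation, in which all rotators share the angular momentum equally. The deformations are the elements of $\mathcal J$.

For a momentum $k=(\omega,p)$ let $\hat k^2=\sum_\mu(2-2\cos k_\mu)$. The symbol of $P$ is

$$(2.2)\qquad \hat P(k)_{\mu\nu}=\mathbb 1_{\mu=\nu}-\frac{(e^{ik_\mu}-1)(e^{-ik_\nu}-1)}{\hat k^2},\qquad k\ne0.$$

For $p=0$ and every $\omega$, including $\omega=0$, it is the projection onto the spatial components.

LEMMA 2.1. *The norm of $P$ on $\ell^q$ is at most $C$ for $4/3\le q\le4$.*

PROOF. On $\mathbb Z^D$ the discrete Calderón–Zygmund inequality bounds all second differences of $f$ in $\ell^q$ by $C\|\Delta f\|_q$. Since $\Delta(\eta-\Delta)^{-1}$ has norm at most 2, the operators $\mathsf d(\eta-\Delta)^{-1}\mathsf d^*$ are bounded uniformly in $\eta>0$. Their kernels are summable, so periodization does not increase their norms. As $\eta\downarrow0$ they converge on $\mathbb T$ to $1-P$ minus the projection onto $e_0$. □

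Let $\varepsilon_p>0$ solve $2\cosh\varepsilon_p=2+\hat p^2$ for each nonzero momentum $p$ of $\Lambda$. Then

$$(2.3)\qquad Z_G(T):=\frac{(2\pi\beta)^{\dim\mathcal J/2}}{\operatorname{covol}\mathcal K}=(2\pi\beta)^{dTV/2}\prod_{p\ne0}\frac1{2\sinh(T\varepsilon_p/2)}.$$

Indeed, $\dim\mathcal J=dTV$. The squared covolume of the lattice of all integer flows is the number of spanning trees, $\det'(-\Delta)/TV$. That lattice consists of translates of $\mathcal K$ in hyperplanes at spacing $|e_0/V|=(T/V)^{1/2}$. Finally, $\det'(-\Delta)=T^2\prod_{p\ne0}4\sinh^2(T\varepsilon_p/2)$.

2.3. *Summation of the vortices.* Two plaquettes are adjacent if they are faces of one 3-cell. A *polymer* is a nonzero closed integer 2-form $\gamma$ with connected support, and its size is $\|\gamma\|=\|\gamma\|_1\le|\gamma|^2$. Two polymers are compatible if their supports neither meet nor are adjacent. Every closed integer 2-form is uniquely a sum of compatible polymers, and at most $C^r$ polymers of size $r$ contain a given plaquette.

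Give $\gamma$ the activity $e^{-2\pi^2\sigma|\gamma|^2}\zeta(\gamma)$, where $|\zeta(\gamma)|=1$. For large $\sigma$ the cluster expansion converges; see [17] and [10], Chapter 5. It states that the logarithm of the partition function of any family of polymers on $\mathbb T$ is $\sum_Xz_X\prod_{\gamma\in X}\zeta(\gamma)$. Here $X$ runs over the clusters, that is, the finite multisets from the family with connected incompatibility graph. The real numbers $z_X$ depend neither on $\zeta$ nor on the family. With $\|X\|=\sum_{\gamma\in X}\|\gamma\|$, both on $\mathbb T$ and on $\mathbb Z^D$,

$$(2.4)\qquad\sum_{X\text{ containing a given plaquette}}|z_X|\,e^{2\|X\|}\le C\delta.$$

Since $D\ge3$, a polymer on $\mathbb Z^D$ equals $\mathsf dm_\gamma$ for an integer 1-form $m_\gamma$ which is supported in a cube of side $C\|\gamma\|$ around $\gamma$ and is bounded by $C\|\gamma\|$; see [11], Lemma 1. Put $m_X=\sum_{\gamma\in X}m_\gamma$. Then

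$$(2.5)\qquad\operatorname{diam}\operatorname{supp}m_X\le C\|X\|,\qquad\|m_X\|_1\le C\|X\|^{D+1},\qquad|(m_X,e_\mu)|\le C\|X\|^2.$$

The last bound holds because $e_\mu$ is $\mathsf d^*$ of a 2-form with linear coefficients. Choose from each translation class of clusters on $\mathbb Z^D$ one that touches the origin, and define

$$w(j)=\sum_{\|X\|\le L/10}z_X\cos2\pi(m_X,j),\qquad W(j)=\sum_{x\in\mathbb T}w(j(\cdot+x)).$$

The function $w$ does not depend on $T$. When $\mathsf d^*j$ is integer-valued, $W(j)$ does not depend on the choice of the $m_\gamma$. We may therefore average $w$ over the point group of $\mathbb Z^D$, and assume that it is invariant. By (2.4), (2.5) and Hölder's inequality,

$$(2.6)\qquad|\nabla^lW(j)[v_1,\dots,v_l]|\le C\delta\prod_i\|v_i\|_{q_i},\qquad\sum_i\frac1{q_i}=1,\quad1\le l\le4.$$

Likewise the entries of $\nabla^lW$ decay exponentially in the distance between the edges, uniformly in $j$.

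Let $\Gamma=\beta P-\sigma\mathsf d^*\mathsf d=(\beta+\sigma\Delta)P$, so that $\beta P/2\le\Gamma\le\beta P$. Let $\phi$ be centered Gaussian with covariance $\Gamma$, and set

$$\Phi_T(\xi)=\log E[e^{W(\xi+\phi)}].$$

PROPOSITION 2.2. *For every integer 1-form $I$, up to a negligible error,*

$$(2.7)\qquad\log Z(I)=\log Z_G(T)-\frac{|a|^2}{2\beta}+\Phi_T(a).$$

PROOF. *Step* 1. The dual lattice of $\mathcal K$ consists of the $Pm$ with $m$ integer, and $(Pm,I)\equiv-(m,a)$ modulo 1. Moreover $\beta|Pm|^2=\sigma|\mathsf dm|^2+(m,\Gamma m)$. Poisson's formula gives $Z(I)=Z_G(T)e^{-|a|^2/2\beta}Y$, where

$$Y=\sum_me^{-2\pi^2\sigma|\mathsf dm|^2}E[e^{2\pi i(m,a+\phi)}].$$

The sum is over integer 1-forms modulo those in $\mathcal J^\perp$, which are the closed ones with zero spatial periods.

Let $c_i$, $1\le i\le d$, be the indicator of the edges of direction $i$ that cross a fixed hyperplane. The classes are represented by $m=m_q+\sum_il_ic_i$, where $l\in\mathbb Z^d$, $q$ ranges over the derivatives of integer 1-forms, and $\mathsf dm_q=q$. Put $h_i=e_i/(TL^{d-1})$ and write $\phi=\phi'+y\cdot h$. Here $\phi'$ lies in the range of $\mathsf d^*$, and $y\in\mathbb R^d$ is independent of $\phi'$, with centered Gaussian density $g$ of variance $\beta TL^{d-2}$ in each coordinate. We have $(c_i,\phi)=y_i$. With $b_i=(c_i,a)$, Poisson's formula in $l$ gives

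$$Y=\sum_{y\in\mathbb Z^d-b}g(y)\,E[\Xi(a+\phi'+y\cdot h)],\qquad\Xi(j)=\sum_qe^{-2\pi^2\sigma|q|^2}e^{2\pi i(m_q,j)}.$$

Each $j$ occurring here pairs integrally with all closed integer 1-forms. Hence $e^{2\pi i(m_q,j)}$ is a multiplicative function of $q$ alone.

*Step* 2. Call a polymer small if its size is at most $L/10$. A small polymer lifts to $\mathbb Z^D$ and is exact. Thus $q$ is exact if and only if the sum $q'$ of its large polymers is exact. For fixed $q'$, the remaining sum is the partition function $\Xi_{q'}(j)$ of the small polymers compatible with $q'$. The expansion and the symmetry $X\mapsto-X$ give $\Xi_0>0$, and (2.4) gives $|\Xi_{q'}|\le e^{\|q'\|_1}\Xi_0$. Therefore

$$|\Xi/\Xi_0-1|\le\prod_{\gamma\text{ large}}(1+e^{-\sigma\|\gamma\|})-1=O(e^{-cL}).$$

Clusters of size at most $L/10$ also lift to $\mathbb Z^D$, and by (2.4) the others contribute $O(e^{-cL})$ to $\log\Xi_0$. So $\Xi(j)=e^{W(j)}(1+O(e^{-cL}))$.

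*Step* 3. It remains to replace the sum over $y$ by an integral. Fix $j$ and let $F(y)=g(y)e^{W(j+y\cdot h)}$. For real $y'$ with $|y'|=\sqrt L$ we have $|g(y+iy')|\le Cg(y)$, and by (2.5)

$$2\pi|(m_X,y'\cdot h)|\le\frac{C\|X\|^2\sqrt L}{TL^{d-1}}\le\|X\|.$$

Since $\operatorname{Re}\cos(s+is')=\cos s\cosh s'$, the shift by $iy'$ changes the real part of $W$ by at most $C\delta\,TV\cdot L/(TL^{d-1})^2\le C$. Thus $|F(y+iy')|\le CF(y)$. Moving the contour, we obtain

$$\Big|\int F(y)e^{2\pi il\cdot y}\,dy\Big|\le Ce^{-2\pi\sqrt L|l|}\int F(y)\,dy.$$

One more use of Poisson's formula shows that $\sum_{y\in\mathbb Z^d-b}F(y)=(1+O(e^{-\sqrt L}))\int F$. □

2.4. *The Hessian.* By (2.6), the effective energy of deformations, $\frac12(\phi,\Gamma^{-1}\phi)-W(\xi+\phi)$, has Hessian at least $1/2\beta$ on $\mathcal J$, for all $\phi$ and $\xi$. This is our substitute for the infinitesimal rigidity of [12]. We use it through the following equation.

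Let $S$ be a symmetric operator on 1-forms such that $S^2$ has norm at most $C\beta$ on $\ell^q$ for $4/3\le q\le4$. Let $B$ be a family of independent two-sided Brownian motions indexed by the edges. For $\lambda\in[0,1]$ consider

$$(2.10)\qquad j(s)=\xi+\sqrt2\int_{-\infty}^se^{r-s}S\,dB(r)+\lambda\int_{-\infty}^se^{r-s}S^2\nabla W(j(r))\,dr.$$

The last term is bounded, and it is Lipschitz in $j$ with constant $C\beta\delta\le1/2$. So there is a unique solution. The process $j-\xi$ is a stationary Langevin diffusion, and its law at each time is the Gaussian law $N(0,S^2)$ reweighted by $e^{\lambda W(\xi+\cdot)}$.

LEMMA 2.3. *Let $\Psi_S(\xi)=\log E[e^{W(\xi+\phi)}]$, where $\phi$ has the law $N(0,S^2)$. Then*

$$|\nabla^l\Psi_S(\xi)[v_1,\dots,v_l]|\le C\delta\prod_i\|v_i\|_l,\qquad l=2,3,4.$$

*In particular, this holds for $\Phi_T$.*

PROOF. Take $\lambda=1$, so that $\nabla\Psi_S(\xi)=E[\nabla W(j(0))]$. By the implicit function theorem, $j$ is pathwise smooth in $\xi$. Let $j^{(i)}$ be its $i$th derivative in the direction $v$. Each $j^{(i)}$ solves a linear equation with the operator

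$$f\mapsto\int_{-\infty}^se^{r-s}S^2\nabla^2W(j(r))f(r)\,dr,$$

whose norm is at most $1/2$ for $\sup_s\|f(s)\|_q$. The source is $v$ for $i=1$. For $i=2,3$ it is the same time average of $S^2$ applied, respectively, to

$$\nabla^3W[j^{(1)},j^{(1)}],\qquad3\nabla^3W[j^{(1)},j^{(2)}]+\nabla^4W[j^{(1)},j^{(1)},j^{(1)}].$$

Hence (2.6) gives $\sup_s\|j^{(i)}(s)\|_{l/i}\le C\|v\|_l^i$ for $1\le i<l$. Now differentiate $E[(\nabla W(j(0)),v)]$ a further $l-1$ times, apply (2.6) and polarize. The last assertion follows from Lemma 2.1. □

**3. The tower and the spin waves.** Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the numbers $2\pi\sum_{p\in\mathbb Z^d\setminus\{0\}}|p|N_p$, listed with multiplicity, where $(N_p)$ runs over the finitely supported families of nonnegative integers. In particular $\lambda_1=2\pi$.

THEOREM 3.1. *Let $d\ge2$ and $\beta\ge\beta_0(d)$. The following hold for large $L$.*

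(i) *$E_{n,1}-E_n\ge c/L$ for every $n\in\mathbb Z$.*

(ii) *There is $\chi_L>0$ such that, for every $n\in\mathbb Z$,*

$$\Big|E_n-E_0-\frac{n^2}{2\chi_LV}\Big|\le\frac{Cn^4}{V^3},\qquad E_n-E_0\ge\frac{n^2}{5\beta V}.$$

*The energy density $e(u)=\lim_{L\to\infty}(E_{\lfloor uV\rfloor}-E_0)/V$ exists, and $\chi_L$ converges to $\chi=\lim_{u\to0}u^2/2e(u)$. Moreover $|\chi^{-1}-\beta^{-1}|\le C\delta$.*

(iii) *If $n=n(L)$ satisfies $n/V\to0$, then $L(E_{n,i}-E_n)\to\lambda_i$ for every $i$.*

By (ii), a state with excitation energy $O(1/L)$ has $n^2=O(V/L)$. Thus (ii) and (iii) describe all such states, and this is (1.2).

The correlation length of the cylinder is the inverse of the spectral gap of $H$. The helicity modulus $\Upsilon_L$ of the cubic torus $T=L$ is $L^{1-d}$ times the second derivative at $\alpha=0$ of the twisted free energy $-\log\operatorname{Tr}e^{i\alpha Q-LH}$.

COROLLARY 3.2. *The correlation length is $(2\chi+o(1))L^d$, and $\Upsilon_L\to\chi$.*

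The proofs use the next proposition, which is established in Section 5. Write $\bar u=\min(|u|,1)$.

PROPOSITION 3.3. (i) *For every $u\in\mathbb R$ and $T=L^2$, the quotient $\Phi_T(ue_0)/TV$ converges as $L\to\infty$.*

(ii) *There is a number $G_L(u)$, independent of $T$, such that uniformly in $u\in\mathbb R$ and $L\le T\le L^2$,*

$$\Phi_T(ue_0)=TG_L(u)+O\big((\bar u+L^{-1/4})e^{-cT/L}+TL^{-11/8}\big).$$

PROOF OF THEOREM 3.1. *Step* 1. Put $u=n/V$. By (2.1), (2.3), (2.7) and Proposition 3.3(ii), there is $\bar E_n$, independent of $T$, such that

$$(3.1)\qquad\log Z_n(T)=-T\bar E_n-\sum_{p\ne0}\log(1-e^{-T\varepsilon_p})+O\big((\bar u+L^{-1/4})e^{-cT/L}+TL^{-11/8}\big).$$

Since $\varepsilon_p\ge c|p|$, the sum is $O(e^{-cT/L})$. As the proof in Section 5 shows, the constant in front of $e^{-cT/L}$ depends only on $d$. So there is an integer $K=K(d)$ such that $Z_n(2KL)\ge\frac34Z_n(KL)^2$ for all $n$ and large $L$.

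The probabilities $\pi_i=e^{-KLE_{n,i}}/Z_n(KL)$ then satisfy $\pi_0\ge\sum_i\pi_i^2\ge3/4$. Hence $\sum_{i\ge1}\pi_i/\pi_0\le1/3$, and

$$(3.2)\qquad\sum_{i\ge1}e^{-T(E_{n,i}-E_n)}\le3^{-T/KL},\qquad T\ge KL.$$

This proves (i).

*Step* 2. Take $T=L^2$ and set

$$f_L(u)=\frac{u^2}{2\beta}-\frac{\Phi_T(ue_0)-\Phi_T(0)}{TV}.$$

By (2.7) and (3.2), $E_n-E_0-Vf_L(n/V)$ is negligible. For $n\ne0$ it is therefore much smaller than $n^4/V^3$ and $n^2/V$. The function $f_L$ is even. Since $\|e_0\|_l^l=TV$, Lemma 2.3 gives

$$|f_L''-\beta^{-1}|\le C\delta,\qquad|f_L''''|\le C\delta.$$

Both inequalities in (ii) follow with $\chi_L=1/f_L''(0)$. By Proposition 3.3(i) the $f_L$ converge pointwise, hence locally uniformly, and the limit is $e$. In the bound $|f_L(u)/u^2-1/2\chi_L|\le Cu^2$, let first $L\to\infty$ and then $u\to0$. This gives the rest of (ii).

*Step* 3. Comparing (3.1) and (3.2) at $T=L^2$ gives $E_n-\bar E_n=O(L^{-11/8})$. So (3.1) holds with $E_n$ in place of $\bar E_n$. Suppose $u\to0$ and $T/L\to\tau\ge1$. Since $L\varepsilon_{2\pi p/L}\to2\pi|p|$, dominated convergence yields

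$$(3.3)\qquad\sum_ie^{-T(E_{n,i}-E_n)}\to\prod_{p\in\mathbb Z^d\setminus\{0\}}(1-e^{-2\pi\tau|p|})^{-1}=\sum_ie^{-\tau\lambda_i}.$$

By monotonicity $T$ may be replaced by $\tau L$. Thus the Laplace transforms of the counting measures of the points $L(E_{n,i}-E_n)$ converge on a half-line. By the extended continuity theorem ([7], Section XIII.1), their distribution functions converge at all continuity points of the limit. This is (iii). □

PROOF OF COROLLARY 3.2. By (i) and (ii), the gap of $H$ is $E_1-E_0\sim1/(2\chi V)$. Next,

$$\Upsilon_L=L^{1-d}\sum_nn^2Z_n(L)\Big/\sum_nZ_n(L).$$

By Step 3, $e^{LE_n}Z_n(L)$ is bounded uniformly in $n$, and converges to a positive constant when $n/V\to0$. Together with (ii), this shows that the law of $n/L^{(d-1)/2}$ under the weights $Z_n(L)$ has uniformly Gaussian tails and converges to $N(0,\chi)$. □

**4. Motion of the magnetization.** Let

$$M(\theta)=\frac1V\sum_{x\in\Lambda}e^{i\theta_x},\qquad\Theta(\theta)=\arg M(\theta).$$

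The angle $\Theta$ minimizes $\sum_x|e^{i\theta_x}-e^{i\alpha}|^2$ over $\alpha$, so it is the least-squares coordinate of [12]. Write $M_t=M(\theta(t))$, $\Theta_t=\Theta(\theta(t))$ and $\mu_L^2=E|M_0|^2$.

THEOREM 4.1. *Under the assumptions of Theorem 3.1, the following hold as $L\to\infty$.*

(i) *$\liminf\mu_L>0$, and $|M_0|-\mu_L\to0$ in probability.*

(ii) *For each $n$, with a suitable phase of $\psi_n$, $\|\psi_n-e^{in\Theta}\psi_0\|_{L^2}\to0$.*

(iii) *The finite-dimensional distributions of $(\Theta_{\lfloor tV\rfloor})_{t\ge0}$ converge to those of $\vartheta+\chi^{-1/2}b(t)$ modulo $2\pi$. Here $\vartheta$ is uniform and $b$ is an independent standard Brownian motion.*

We first show that $M$ hardly moves during a time in which the spin waves relax.

LEMMA 4.2. *Let $t_*=\lceil L^{3/2}\rceil$. Then $\liminf\mu_L>0$ and $E|M_0-M_{t_*}|^2\to0$.*

PROOF. *Step* 1. Let $T=L^2$, $t\in\{0,t_*\}$, $\bar x=(0,x)$ and $\bar y=(t,y)$. Let $I$ be a unit current along a path in $[0,t]\times\Lambda$, with $\mathsf d^*I=\mathbb 1_{\bar x}-\mathbb 1_{\bar y}$. As in (2.1), and since $Z(-I)=Z(I)$,

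$$Z(I)=\operatorname{Tr}_{\mathcal H_0}\big[e^{-(T-t)H}e^{-i\theta_y}e^{-tH}e^{i\theta_x}\big].$$

By (3.2) and (2.7), uniformly in $x$ and $y$,

$$(4.1)\qquad E[e^{i(\theta_x(0)-\theta_y(t))}]=J(a)+o(1),\qquad J(a):=e^{-|a|^2/2\beta+\Phi_T(a)-\Phi_T(0)}.$$

Since $\Phi_T$ is even, Lemma 2.3 shows that $J(a)\ge e^{-|a|^2/\beta}$. It also shows that $J$ is Lipschitz on bounded subsets of $\ell^2$, uniformly in $L$.

*Step* 2. We approximate $a$ by two local pieces. On $\mathbb Z^D$ let

$$\rho_l=(1+\Delta/4D)^l\mathbb 1_0,\qquad g_l=\frac1{4D}\sum_{i<l}\rho_i,\qquad b=\mathsf dg_l.$$

Thus $\rho_l$ is the law of the lazy random walk after $l$ steps. The form $b$ has finite support, $\mathsf d^*b=\mathbb 1_0-\rho_l$, and $|b|^2\le g_l(0)\le C$ by transience. Denote its translates by $b_z$.

Let $\Sigma=[-L,t+L]\times\Lambda$, and let $I'$ be any real 1-form on $\Sigma$ with $\mathsf d^*I'=\rho:=\rho_l(\cdot-\bar x)-\rho_l(\cdot-\bar y)$. The form $I-b_{\bar x}+b_{\bar y}-I'$ is divergence-free and vanishes outside $\Sigma$, so it belongs to $\mathcal J$. Since the $b_z$ are exact,

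$$a-b_{\bar x}+b_{\bar y}=(1-P)I'.$$

By duality, the least possible $|I'|$ is the supremum of $(\rho,f)$ over functions on $\Sigma$ with $|\mathsf df|\le1$. On each of the blocks $[-L,L]\times\Lambda$ and $[t-L,t+L]\times\Lambda$, the Sobolev–Poincaré inequality bounds $f$ minus its block mean by $C$ in $\ell^{2D/(D-2)}$. By the Cauchy–Schwarz inequality, the two block means differ by at most $((t+2L)/V)^{1/2}$. Therefore

$$|a-b_{\bar x}+b_{\bar y}|\le C\|\rho_l\|_{2D/(D+2)}+C(t_*/V)^{1/2}.$$

This tends to zero as $L\to\infty$ and then $l\to\infty$. In particular $|a|\le C$, and (4.1) with $t=0$ gives $\liminf\mu_L>0$.

*Step* 3. Fix $l$. Let $\nu$ be $N(0,\Gamma)$ reweighted by $e^W$, and put $O_z^\pm=e^{W(\phi\pm b_z)-W(\phi)}$. These functions are bounded, and their gradients decay exponentially away from $z$, with constants depending on $l$. By the decay of $\nabla^2W$,

$$J(b_{\bar x}-b_{\bar y})-e^{-|b|^2/\beta}\,\nu(O^+_{\bar x}O^-_{\bar y})\to0$$

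as the distance between $\bar x$ and $\bar y$ tends to infinity, uniformly in $L$.

The average of $O^\pm_z$ over a time slice has a gradient of norm $O(V^{-1/2})$. The Hessian bound of Section 2.4 and the Brascamp–Lieb inequality [4] give $\operatorname{Var}_\nu F\le2\beta\,\nu(|\nabla F|^2)$. So that average has variance $O(1/V)$. By translation invariance,

$$V^{-2}\sum_{x,y}J(b_{\bar x}-b_{\bar y})=e^{-|b|^2/\beta}\nu(O_0^+)\nu(O_0^-)+o(1).$$

The main term is the same for $t=0$ and $t=t_*$. Letting $l\to\infty$ and using Steps 1 and 2, we get $E|M_0|^2-E[M_0\overline{M_{t_*}}]\to0$. □

PROOF OF THEOREM 4.1. Let $F$ be a fixed monomial in $M$ and $\overline M$, of charge $n$. Since $|M|\le1$, Lemma 4.2 gives

$$2\big(F\psi_0,(1-e^{-t_*(H-E_0)})F\psi_0\big)=E|F(\theta(0))-F(\theta(t_*))|^2\to0.$$

On the orthogonal complement of $\psi_n$ in $\mathcal H_n$ we have $H-E_0\ge c/L$, and $t_*/L\to\infty$. So the distance from $F\psi_0$ to the line spanned by $\psi_n$ tends to zero. The choice $F=|M|^2$ proves (i). Taking for $F$ a power of $M$ or of $\overline M$ and using (i), we obtain (ii).

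By (ii), $e^{in'\Theta}\psi_n-\psi_{n+n'}\to0$. Let $t_1<\cdots<t_r$. The expectation of $\exp(i\sum_mn_m\Theta_{\lfloor t_mV\rfloor})$ is the expectation in $\psi_0$ of a product of contractions, namely the $e^{in_m\Theta}$ and powers of $e^{-(H-E_0)}$. Apply them one at a time and use Theorem 3.1(ii). The limit is

$$\mathbb 1_{\{n_1+\cdots+n_r=0\}}\exp\Big(-\frac1{2\chi}\sum_{m<r}(t_{m+1}-t_m)(n_1+\cdots+n_m)^2\Big).$$

These are the Fourier coefficients of the law in (iii). □

**5. Proof of Proposition 3.3.** We separate the wavelengths below and above a scale $R$, where $R_0(d)\le R\le L$. Put

$$S=\Gamma^{1/2}(1-e^{R^2\Delta}),\qquad\Gamma_*=\Gamma-S^2,\qquad\Psi=\Psi_S.$$

The heat semigroup contracts $\ell^q$, so Lemma 2.3 applies to $\Psi$. If $\phi_*$ has the law $N(0,\Gamma_*)$, then

$$(5.1)\qquad\Phi_T(ue_0)=\log E[e^{\Psi(ue_0+\phi_*)}].$$

We have $0\le\Gamma_*\le\beta$ and $\Gamma_*\le2\beta e^{R^2\Delta}$. Hence every coordinate of $\phi_*$ has variance at most $C\beta R^{-D}$. The 1-form $\nabla\Psi(ue_0)$ is invariant under translations and spatial reflections. It is thus a multiple of $e_0$, and

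$$(5.2)\qquad(\nabla\Psi(ue_0),\phi_*)=0.$$

The next lemma says that the short waves do not feel the size of the torus.

LEMMA 5.1. *Let $\eta=L^Ce^{-cL/R}$. There are a number $g_{L,R}(u)$ and a periodic matrix function $\hat A_u(k)$, both independent of $T$, with the following properties, uniformly in $u$.*

(i) *$\Psi(ue_0)=TVg_{L,R}(u)+O(\eta)$. For fixed $R$, $g_{L,R}(u)$ converges as $L\to\infty$.*

(ii) *$\hat A_u$ is analytic and bounded by $C\delta$ in the tube $\max_\mu|\operatorname{Im}k_\mu|<1/R$. At the momenta of $\mathbb T$, it differs from the symbol of $\nabla^2\Psi(ue_0)$ by $O(\eta)$.*

(iii) *$\hat A_0(0)$ is a scalar matrix $a_0$, and $|\hat A_u(0)-a_0|\le C\delta\bar u+O(\eta)$.*

PROOF. *Step* 1. The symbol of $S$ is

$$(\beta-\sigma\hat k^2)^{1/2}\cdot\hat k^2\hat P(k)\cdot\frac{1-e^{-R^2\hat k^2}}{\hat k^2}.$$

Each of the three factors is analytic in the tube. There $\operatorname{Re}\hat k^2\ge c|\operatorname{Re}k|^2-CR^{-2}$, where $|\operatorname{Re}k|$ is the distance to $2\pi\mathbb Z^D$. The second factor is at most $C(|\operatorname{Re}k|^2+R^{-2})$, and the third is at most $C(|\operatorname{Re}k|^2+R^{-2})^{-1}$. So the symbol is bounded by $C\sqrt\beta$.

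Consequently $S$ is the periodization of an operator on $\mathbb Z^D$ which has norm at most $C\sqrt\beta$ for each of the norms $|e^{y\cdot x}f|$, $\|y\|_\infty\le1/R$. Summing over the signs of the coordinates of $y$ and passing to the dual, we get the same bound for

$$\|f\|_{(\alpha)}=|e^{-\alpha\|x\|_1}f|,\qquad0\le\alpha\le1/R.$$

By (2.4) and (2.5), $\nabla^2W$ has norm at most $C\delta$ for all these norms. From now on $\alpha=1/2R$. The same bounds give

$$(5.3)\qquad\|(\nabla^2W(j)-\nabla^2W(j'))f\|_{(2\alpha)}\le C\delta\|j-j'\|_{(\alpha)}\|f\|_{(\alpha)}.$$

*Step* 2. On $\mathbb Z^D$, equation (2.10) with $\xi=ue_0$ is a contraction for the norm $\sup_s(E\|j(s)\|_{(\alpha)}^2)^{1/2}$. Let $j$ be its solution for independent Brownian motions on all edges. Let $j'$ be the solution when the Brownian motions of a fundamental domain of $\mathbb T$, centered at the origin, are extended periodically. Then $j'$ is the solution on $\mathbb T$. The two noises agree within distance $L/3$ of the origin, so

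$$(5.4)\qquad\sup_s\big(E\|j(s)-j'(s)\|_{(\alpha)}^2\big)^{1/2}=O(\eta).$$

Differentiation in $\lambda$ gives $\Psi(ue_0)=TV\int_0^1E[w(j'(0))]\,d\lambda$. Thus the formula in (i) holds with

$$g_{L,R}(u)=\int_0^1E[w(j(0))]\,d\lambda.$$

For fixed $R$, this depends on $L$ only through the cutoff in $w$. By (2.4), $w$ and $\nabla W$ converge uniformly as the cutoff is removed, and hence so does the fixed point $j$. This proves (i).

*Step* 3. Let $\lambda=1$. For a 1-form $v$ on $\mathbb Z^D$ solve

$$f(s)=v+\int_{-\infty}^se^{r-s}S^2\nabla^2W(j(r))f(r)\,dr,$$

and set $A_uv=E[\nabla^2W(j(0))f(0)]$. In each of the norms of Step 1, $f(s)$ is bounded by twice the norm of $v$, and $A_u$ has norm at most $C\delta$. Since $A_u$ commutes with translations, its symbol $\hat A_u$ is analytic and bounded by $C\delta$ in the tube.

For periodic $v$, the same construction with $j'$ gives $\nabla^2\Psi(ue_0)v$, as in Lemma 2.3. Subtract the two equations and use (5.3) and (5.4). This yields

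$$\|A_uv-\nabla^2\Psi(ue_0)v\|_{(2\alpha)}=O(\eta)\|v\|_{(\alpha)}.$$

Taking plane waves for $v$ and evaluating at the origin proves (ii), after enlarging the power of $L$ in $\eta$.

The matrix $\hat A_0(0)$ commutes with the point group of $\mathbb Z^D$, so it is scalar. Apply Lemma 2.3 with $l=2$ and $l=3$ to constant forms. It shows that the symbols of $\nabla^2\Psi(ue_0)$ and $\nabla^2\Psi(0)$ at $k=0$ differ by at most $C\delta\bar u$. With (ii), this gives (iii). □

PROOF OF PROPOSITION 3.3(i). By (5.2) and Lemma 2.3,

$$|\Psi(ue_0+\phi_*)-\Psi(ue_0)|\le C\delta|\phi_*|^2.$$

Since $\beta\delta$ is small, (5.1) gives

$$|\Phi_T(ue_0)-\Psi(ue_0)|\le C\delta\operatorname{Tr}\Gamma_*\le CTVR^{-D}.$$

Use Lemma 5.1(i), and let $L\to\infty$ and then $R\to\infty$. □

PROOF OF PROPOSITION 3.3(ii). Take $R=L^{3/4}$, so that $\eta$ is negligible.

*Step* 1. We show that the long waves are Gaussian. By (5.2) and Lemma 2.3,

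$$\Psi(ue_0+\phi_*)=\Psi(ue_0)+\tfrac12\nabla^2\Psi(ue_0)[\phi_*,\phi_*]+N(\phi_*),\qquad|N(\phi_*)|\le C\delta\|\phi_*\|_3^3.$$

Replace $N$ by $sN$ in (5.1), where $0\le s\le1$. The derivative in $s$ is the mean of $N$ under the corresponding reweighted law. The exponent has Hessian at most $C\delta\le1/2\beta$, so this law has a log-concave density with respect to $N(0,2\Gamma_*)$. Its mean lies in $\mathcal J$ and is invariant under translations and spatial reflections, hence is zero.

By [4], Theorem 5.1, the centered absolute moments of order at least one of a linear function under such a law do not exceed the Gaussian ones. The derivative is therefore $O(TVR^{-3D/2})$. Since $D\ge3$, this is $O(TL^{-11/8})$. Evaluating the Gaussian integral at $s=0$ and using Lemma 5.1, we get

$$(5.5)\qquad\Phi_T(ue_0)=TVg_{L,R}(u)-\frac12\sum_kF(k)+O(TL^{-11/8}),$$

where $k$ runs over the momenta of $\mathbb T$ and

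$$F(k)=\operatorname{tr}\log\big(1-\hat\Gamma_*(k)\hat A_u(k)\big).$$

The function $F$ does not depend on $T$.

*Step* 2. Fix a momentum $p$ of $\Lambda$, and let $\omega$ be complex. Put $\kappa=\max(|\operatorname{Re}k|,1/L)$ and consider the region

$$(5.6)\qquad|\operatorname{Im}\omega|\le c\min(\kappa,1/R).$$

If $p\ne0$, then $\operatorname{Re}\hat k^2\ge c\kappa^2$ there, and $\hat P$ is analytic and bounded by (2.2). If $p=0$, then $\hat P$ is constant. In both cases $\hat\Gamma_*$ is analytic in (5.6), and

$$|\hat\Gamma_*|\le C\beta,\qquad|\hat\Gamma_*-\beta\hat P|\le C\beta R\kappa.$$

In particular $F$ is analytic there. Lemma 5.1 and Cauchy's estimate give $|\hat A_u(k)-a_0|\le C\delta(\bar u+R\kappa)$; the error $O(\eta)$ is absorbed because $R\kappa\ge L^{-1/4}$.

For complex $k$ the matrix $\hat P(k)$ is still idempotent with trace $d$. So $\operatorname{tr}\log(1-\beta a_0\hat P(k))$ equals the constant $F_0=d\log(1-\beta a_0)$, whatever the direction of $k$. Hence, in (5.6),

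$$(5.7)\qquad|F(k)-F_0|\le C(\bar u+R\kappa).$$

*Step* 3. By Poisson's formula,

$$\sum_kF(k)=T\sum_p\sum_{l\in\mathbb Z}\int_{-\pi}^\pi F(\omega,p)e^{ilT\omega}\frac{d\omega}{2\pi}.$$

The term $l=0$ is $T$ times a number independent of $T$. For $l\ne0$, replace $F$ by $F-F_0$. Then move the contour to the upper or lower boundary of (5.6), according to the sign of $l$. Since $T\min(\kappa,1/R)\ge1$, the sum over $l$ is geometric. By (5.7) these terms contribute at most

$$CT\sum_p\int_{-\pi}^\pi(\bar u+R\kappa)e^{-cT\min(\kappa,1/R)}\,d\omega.$$

The part with $\kappa>1/R$ is negligible. In the other part substitute $k'=Lk$ and $\kappa'=\max(|k'|,1)$. It is at most

$$C\frac TL\sum_{p'\in2\pi\mathbb Z^d}\int_{\mathbb R}\Big(\bar u+\frac RL\kappa'\Big)e^{-c\kappa'T/L}\,d\omega'\le C(\bar u+L^{-1/4})e^{-cT/L}.$$

Insert this in (5.5) and take real parts. □

**6. Concluding remarks.**

6.1. The vortices change the moment of inertia from $\beta V$ to $\chi V$, but they leave the spin-wave energies unchanged at order $1/L$. The reason is (5.7), which comes from the symmetry between time and space. A nonzero charge density breaks this symmetry. This is why Theorem 3.1(iii) assumes $n/V\to0$, whereas the gap in Theorem 3.1(i) holds at every density.

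6.2. The Gaussian form of the Fourier coefficients of $v$ enters through Proposition 2.2. For the cosine interaction these coefficients are Bessel functions, whose logarithms are not uniformly concave in the index, and we have no analogue of the Hessian bound of Section 2.4. Long-range order is known for that model [8], but the extension of the convex representation to it is open, as already noted in [5].
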